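\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\rr{\mathbb{R}}
\def\rn{\mathbb{R}^n}
\def\eps{\varepsilon}
\def\tO{\widetilde O}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cJ{\mathcal J}
\def\cX{\mathcal X}
\def\one{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}


\title[Solutions are dense among supersolutions]{Density of solutions among supersolutions for scalar curvature type equations on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A limit of positive solutions of a scalar curvature type equation is again a solution when the energy stays bounded. We show that without this bound, only the differential inequality survives. On closed negatively curved manifolds of dimension $n\geq7$, and for an open set of potentials, every supersolution is a limit of smooth solutions of one and the same equation. This is false for $n\le 6$.
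\end{abstract}
\maketitle

\section{Introduction and statement of the results}

Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $n\geq3$, $\Delta_g:=-\dv_g\nabla$, and $h\in C^\infty(M)$ is such that $\Delta_g+h$ is coercive. Our subject is the set $\cS$ of all smooth positive solutions of
\begin{equation}\label{eq:1}
\Delta_gu+hu=u^p\ \hbox{ in }M,\qquad p:=\frac{n+2}{n-2}.
\end{equation}
A point of $M$ is a blow-up point of a sequence $(u_k)$ in $\cS$ if the supremum of $u_k$ on each of its neighborhoods tends to infinity. When the energy $\int u_k^{p+1}$ is bounded, a subsequence splits into a nonnegative solution and finitely many peaks (Struwe \cite{Str}, and Druet--Hebey--Robert \cite{DHR} for the pointwise theory). The blow-up set is then finite, and the limit solves \eqref{eq:1}.

\medskip\noindent The behavior of $\cS$ depends on the position of $h$ with respect to $c_nR_g$, where $c_n:=\frac{n-2}{4(n-1)}$ and $R_g$ is the scalar curvature. If $h<c_nR_g$, then $\cS$ is compact (Li--Zhu \cite{LZ}, Druet \cite{Dr2}, see also Hebey \cite{Heb}). If $h=c_nR_g$, compactness holds off the round sphere for $n\le24$ and can fail for $n\geq25$ (Khuri--Marques--Schoen \cite{KMS}, Brendle \cite{Bre}, Brendle--Marques \cite{BM}). Robert--V\'etois \cite{RV} showed that arbitrarily small smooth perturbations of $c_nR_g$ allow any finite number of peaks to accumulate at one point, so that blow-up need not be isolated in the sense of Schoen. Other clusters and towers with varying potentials are in Druet--Hebey \cite{DH}, Pistoia--Vaira \cite{PV}, Thizy--V\'etois \cite{TV} and Premoselli \cite{Pre}.

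\medskip\noindent If $h>c_nR_g$ and $n\geq7$, sequences of bounded energy do not blow up (Druet \cite{Dr1}, see also \cite{Heb}), but the energy may be unbounded. On round spheres, Chen--Wei--Yan \cite{CWY} and V\'etois--Wang \cite{VW} built solutions with many peaks along a circle. Gong--Li \cite{GL} obtained unbounded energy for the Yamabe equation of a suitable metric when $n\geq25$. That $\cS$ is nonempty in every dimension was proved only recently, by Chen--Ma \cite{CM}. In the examples above, the blow-up set is small and the limit still solves the equation.

\medskip\noindent We ask here how far from isolated the blow-up of a \emph{fixed} equation can be, and what all the limits of its solutions are. Fatou's lemma gives one constraint: the limits belong to the convex set of supersolutions
$$\cS^+:=\{v\in L^p(M):\ v\geq0,\ \Delta_gv+hv\geq v^p\hbox{ as distributions}\}.$$
Our result is that there may be no other constraint.

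\begin{theorem}\label{th:main}
Assume that $h>c_nR_g$ and that the metric $(h-c_nR_g)\,g$ has negative sectional curvature. Then the closure of $\cS$ in $L^1(M)$ is equal to $\cS^+$ if and only if $n\geq7$.
\end{theorem}

\noindent The assumptions are open in $(g,h)$ and involve no symmetry. They hold for every constant $h>0$ on a hyperbolic manifold, and for every large constant $h$ on any negatively curved manifold. For instance, on a hyperbolic $7$-manifold, solutions of the single equation $\Delta_gu+u=u^{9/5}$ converge almost everywhere to any prescribed constant in $[0,1]$.

\begin{corollary}\label{cor}
Under the same assumptions, let $n\geq7$. Then there is a sequence in $\cS$ which has a smooth positive limit in $L^1(M)$, which blows up at every point of $M$, and whose energy in every ball tends to infinity. The set $\cS$ is bounded in $L^q(M)$ if and only if $q\le p$. Some limits of solutions are unbounded in every open set.
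\end{corollary}

\noindent Theorem \ref{th:main} has the form of an $h$-principle. It may be compared with the results of Lohkamp \cite{Loh} on scalar curvature, where the unknown is the whole metric. Here the equation is determined and elliptic, and no coefficient is at our disposal. We do not know whether the curvature assumption can be removed.

\medskip\noindent The defect $\Delta_gv+hv-v^p$ is produced by a cloud of peaks that fills $M$. Such a cloud is not in equilibrium by itself. We hold each of its peaks in place by threading through it many chains of much smaller peaks, which follow long closed geodesics. Negative curvature provides enough of these geodesics and makes the chains stiff.

Several tools are borrowed. Reductions in weighted sup norms come from del Pino--Felmer--Musso \cite{DFM} and, with unboundedly many peaks, from Wei--Yan \cite{WY}. Chains along geodesics and flux balancing are familiar for constant mean curvature hypersurfaces (Butscher--Mazzeo \cite{BuM}). Concentration along a geodesic for a higher exponent is studied by D\'avila--Pistoia--Vaira \cite{DPV}. Weighting closed orbits by the unstable Jacobian is classical (Bowen--Ruelle \cite{BR}, Parry \cite{Par}).

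\section{Proofs}

We write $m:=\frac{n-2}2$ and $P:=\Delta_g+h$, and we denote by $G$ both $P^{-1}$ and its positive kernel. The distance in $M$ is $d$.

\subsection{First reductions and notation}

\begin{lemma}\label{lem:dense}
The set $\cS^+$ is bounded in $L^p$ and closed in $L^1$. The smooth functions $v>0$ such that $Pv>v^p$ and $P-pv^{p-1}$ is invertible are dense in $\cS^+$.
\end{lemma}

\begin{proof}
The first two claims follow by testing with the first eigenfunction $\varphi_1>0$ of $P$ and from Fatou's lemma. Since $s\varphi_1\in\cS^+$ for small $s>0$, it suffices to approximate $v\in\cS^+\setminus\{0\}$. The function $v_t:=e^{-tP}v$ is smooth and positive, and $e^{-tP}1\le e^{Ct}$. Jensen's inequality gives $Pv_t\geq e^{-C(p-1)t}v_t^p$. Hence $sv_t$ is a strict supersolution for $0<s<e^{-Ct}$. The operator $P-p(sv_t)^{p-1}$ is invertible for all $s$ outside a discrete set.
\end{proof}

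\noindent Until \S\ref{sec:low} we assume $n\geq7$, so that $1<p<2$, and we fix $v$ as in Lemma \ref{lem:dense}. We construct $u_\eps\in\cS$ with $u_\eps\to v$ in $L^1$ as $\eps\to0$. By the conformal covariance of $\Delta_g+c_nR_g$, we may replace $g$ by $(h-c_nR_g)g$. Thus
$$h=c_nR_g+1\quad\hbox{and $g$ has negative curvature.}$$
Constants in $\lesssim$, $\asymp$, $O(\cdot)$ and all limits are uniform in the parameters below. The letter $c$ denotes small positive constants, and $\iota>0$ is fixed and much smaller than the injectivity radius. We recall that $G\asymp d^{2-n}$ and that, near the diagonal, $|\nabla^k(G-\omega d^{2-n})|\lesssim d^{4-n-k}$ for $k=0,1$, where $1/\omega=(n-2)|\mathbb S^{n-1}|$.

Let $U(x):=(\sqrt{n(n-2)}/(1+|x|^2))^m$, $a_0:=\int_{\rn}U^2$ and $b_0:=\int_{\rn}U^p$. A peak $i$ has a scale $\delta_i$ and a center $\xi_i$. With $d_i:=d(\cdot,\xi_i)$ and a fixed cutoff $\chi_0$, we set
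$$B_i:=\chi_0(d_i)\,\delta_i^{-m}U(d_i/\delta_i),\qquad W_i:=G(B_i^p).$$
We let $\partial$ stand for $\delta_i\partial_{\delta_i}$ or a component of $\delta_i\partial_{\xi_i}$. Since $PB_i-B_i^p$ and $\partial(PB_i-B_i^p)$ are $O(\delta_i^m(\delta_i+d_i)^{2-n})$, we have
\begin{equation}\label{eq:W}
W_i\asymp\frac{\delta_i^m}{(\delta_i+d_i)^{n-2}},\qquad|W_i-B_i|+|\partial(W_i-B_i)|\lesssim\frac{\delta_i^m}{(\delta_i+d_i)^{n-4}}.
\end{equation}
Let $J(u):=\frac12\int uPu-\frac1{p+1}\int u_+^{p+1}$. Aubin's expansion \cite{Aub} reads $J(B_i)=\hbox{const}+\frac{a_0}2(h-c_nR_g)(\xi_i)\delta_i^2+O(\delta_i^3)$. It comes from Taylor's formula in normal coordinates at $\xi_i$, so the remainder keeps its size under $\partial_{\xi_i}$ and $\delta_i\partial_{\delta_i}$. By \eqref{eq:W}, $\int(B_i-W_i)\partial(B_i^p)=\int(PB_i-B_i^p)\partial W_i=\partial J(B_i)+O(\delta_i^4)$. Therefore
\begin{equation}\label{eq:single}
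\int(B_i-W_i)\,\partial(B_i^p)=\begin{cases}a_0\delta_i^2+O(\delta_i^3)&\hbox{if }\partial=\delta_i\partial_{\delta_i},\\ O(\delta_i^4)&\hbox{if }\partial=\delta_i\partial_{\xi_i}.\end{cases}
\end{equation}

The next lemma describes one peak held by a bundle of lines. Let $\varrho\in C_c^\infty(\rn)$ be a radial probability density, $\varrho_0:=R_0^{-n}\varrho(\cdot/R_0)$ and $U_{t,\zeta}:=t^{-m}U((\cdot-\zeta)/t)$. With $d\theta$ the uniform probability on $\mathbb S^{n-1}$, we set
$$\mathcal E(t,\zeta):=\frac{a_0}2t^2-\Lambda_0b_0\int_{\rn}\varrho_0(x)\int_{\mathbb S^{n-1}}\int_\rr U_{t,\zeta}(x+s\theta)\,ds\,d\theta\,dx.$$

\begin{lemma}\label{lem:E}
For suitable $R_0,\Lambda_0>0$, the point $(1,0)$ is a nondegenerate critical point of $\mathcal E$.
\end{lemma}

\begin{proof}
The triple integral is a positive multiple of $\int U_{t,\zeta}\,(\varrho_0*|x|^{1-n})$, hence of $H(t,\zeta):=t^m\int U^p(x)V((\zeta+tx)/R_0)\,dx$, where $V:=\varrho*|x|^{3-n}$. The function $V$ is smooth and radial, $|\nabla^kV|\lesssim(1+|x|)^{-k}$, and $\nabla^2V(0)$ is negative definite. As $R_0\to\infty$, we get $H(\cdot,0)\to b_0V(0)t^m$ in $C^2_{loc}$ and $R_0^2\nabla_\zeta^2H(1,0)\to b_0\nabla^2V(0)$. Also $\nabla_\zeta H(t,0)=0$. We choose $\Lambda_0$ such that $\partial_t\mathcal E(1,0)=0$. Then $\partial_t^2\mathcal E(1,0)\to a_0(2-m)\neq0$, and any large $R_0$ works.
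\end{proof}

\noindent We fix such $R_0,\Lambda_0$. Let $\pi_k:=k^{2-n}/\sum_{j\geq1}j^{2-n}$. Given $\eps>0$ small, we define $\ell$ by $(n-2)\omega b_0^2(\eps/\ell)^{n-2}=\pi_1a_0\eps^2$, and
\begin{gather*}
\delta:=|\ln\eps|^{-4},\qquad T:=\delta^{-1/2},\qquad\Lambda:=\Lambda_0\delta^{m+1},\qquad\kappa:=e^{-\sqrt{|\ln\eps|}},\\
\lambda:=\eps^m/\ell,\qquad\tau:=a_0\eps^2/\ell,\qquad r:=(\lambda\delta^{2n})^{1/(n-2)}.
\end{gather*}
The \emph{large peaks} will have scale $\delta$. The small ones, called \emph{beads}, will have scale $\eps$ and spacing $\ell$, and $\tau$ is the force transmitted along a chain. We write $\tO(\cdot)$ for a bound up to a fixed power of $1/\delta$. Note that $\kappa$ is smaller than any power of $\delta$, and $\eps$ is smaller than any power of $\kappa$. We have $\ell\asymp\eps^{\frac{n-4}{n-2}}$ and $r=\eps^{\frac12-\frac{n-4}{(n-2)^2}+o(1)}$. Since $n\geq7$,
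\begin{equation}\label{eq:scales}
\frac\eps\ell+\frac\ell r+\frac{r^3}\ell+\frac\lambda{r\tau}+\lambda r^{3-n}=O(\eps^c).
\end{equation}
Finally, using grids in small coordinate cubes, we choose $N\asymp\delta^{-m}$ points $x_a\in M$ at mutual distances $\gtrsim\delta^{m/n}$ such that the measure with mass $b_0\delta^m$ at each $x_a$ converges weakly to $(Pv-v^p)\,dv_g$. Note that $N\Lambda T\asymp\delta^{1/2}$.

\subsection{A system of closed geodesics}

Let $\varphi_t$ be the geodesic flow on the unit tangent bundle $SM$, $\mu$ the Liouville measure, and $\gamma_\theta$ the geodesic with initial vector $\theta$. Let $\varrho_a$ be the law of a unit vector with uniform direction based at $\exp_{x_a}(\delta x)$, where $x$ has density $\varrho_0$.

\begin{proposition}\label{prop:geod}
For $\eps$ small there are finite sets $V_a\subset SM$ such that each $\gamma_\theta$, $\theta\in V_a$, is closed with length $L_\theta=T+O(1)$, and:
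\begin{itemize}
\item[(i)] the tubes of radius $10r$ around all these geodesics are embedded and pairwise disjoint;
\item[(ii)] $\big|\frac\lambda\Lambda\sum_{V_a}F-\int F\,d\varrho_a\big|\lesssim\delta\sup|F|+\delta^2\operatorname{Lip}F$ for all Lipschitz $F$ on $SM$;
\item[(iii)] for all $a$ and all $x\in M$, with $D_\theta(t):=r+d(x,\gamma_\theta(t))$, $|t|\le L_\theta/2$,
\begin{gather*}
\lambda\sum_{\theta\in V_a}\int_{|t|\le\iota}D_\theta^{2-n}\lesssim\Lambda(\delta+d(x,x_a))^{3-n},\\
\lambda\sum_{\theta\in V_a}\int_{|t|\geq\iota}D_\theta^{2-n}\lesssim\Lambda T,\qquad\lambda\sum_{\theta\in V_a}\int D_\theta^{1-n}=\tO(1).
\end{gather*}
\end{itemize}
\end{proposition}

\begin{proof}
Fix a small $r_0>0$. For an interval $I$, let $\mathcal B_I(\theta)$ be the set of $\theta'$ with $d(\varphi_s\theta,\varphi_s\theta')<r_0$ for all $s\in I$, and let $j_I(\theta)$ be the unstable Jacobian of the flow along $\varphi_I\theta$. We use the following standard facts in negative curvature \cite{Bow,BR,FH}, with constants independent of $I$.
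\begin{itemize}
\item Volume lemma: $\mu(\mathcal B_I(\theta))\asymp1/j_I(\theta)$, and $j_I\asymp j_I(\theta)$ on $\mathcal B_I(\theta)$.
\item Specification: there is $T_0$ such that $\varphi_I\theta$ is $\frac{r_0}2$-shadowed by an orbit with a period in $[|I|,|I|+T_0]$.
\item Hyperbolicity: if $\theta'\in\mathcal B_I(\theta)$, then for some $|s_0|\le1$ and all $s\in I$, $d(\varphi_s\theta,\varphi_{s+s_0}\theta')\lesssim e^{-c\operatorname{dist}(s,\partial I)}$.
\item For $t\geq\iota$, the Jacobian of the exponential map at the point with polar coordinates $(t,\theta)$ is $\asymp j_{[0,t]}(\theta)$. (Positive solutions of the Riccati equation approach each other exponentially.)
\end{itemize}

\smallskip\noindent\emph{Step 1: two comparisons.} Consider the geodesics from $x$ to $y$ with length in $[t,t+r_0]$. Lifting to the universal cover shows that the sets $\mathcal B_{[0,t]}$ of their initial vectors are disjoint. The sum of their weights $1/j_{[0,t]}$ is thus bounded, and the area formula gives, for $F\geq0$,
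\begin{equation}\label{eq:sphere}
\int_{S_xM}\int_\iota^{T}F(\gamma_\theta(t))\,dt\,d\theta\lesssim T\int_MF.
\end{equation}

Now let $I=[-T/2,T/2]$. On each orbit having a period in $[T,T+T_0]$, choose one such period $L$, and put the length measure divided by $j_{[0,L]}$. The sum $\beta$ of these measures is invariant, and $\beta(\mathcal B_I(\theta))\asymp1/j_I(\theta)$. Indeed, the lower bound follows from specification. For the upper bound, each arc of these orbits in $\mathcal B_I(\theta)$ lifts to the axis of a deck transformation which sends $\tilde\gamma_\theta(-T/2)$ within distance $T_0+1$ of $\tilde\gamma_\theta(T/2)$. There are boundedly many such transformations.

Let $\eta:=e^{-cT}$, which is smaller than any power of $\eps$. For $F\geq0$ on $SM$, let $F^+(\theta)$ be the supremum of $F(\theta')$ over the $\theta'$ whose orbit is $\eta$-close to that of $\theta$ for times $|s|\le T/3$. By hyperbolicity, $\int_{-1}^1F(\varphi_s\theta)ds\le\int_{-2}^2F^+(\varphi_s\theta')ds$ when $\theta'\in\mathcal B_I(\theta)$. We integrate this against $j_I(\theta)\one_{\theta'\in\mathcal B_I(\theta)}\,d\beta(\theta)\,d\mu(\theta')$, and then exchange $\beta$ and $\mu$. We obtain
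\begin{equation}\label{eq:gibbs}
\int F\,d\beta\lesssim\int F^+d\mu,\qquad\int F\,d\mu\lesssim\int F^+d\beta.
\end{equation}

\smallskip\noindent\emph{Step 2: random choice.} We partition $SM$ into cells $Q$ of diameter $\le\delta^2$, each containing a ball of radius $c\delta^2$. By \eqref{eq:gibbs}, $\beta(Q)\gtrsim\mu(Q)$. For each $a$ and $Q$ we put in $V_a$ exactly $\lfloor\varrho_a(Q)\Lambda/\lambda\rfloor$ random vectors with law $\beta|_Q/\beta(Q)$, all independent. Then (ii) holds, and it still holds after deleting at most $\delta\Lambda/\lambda$ vectors.

The expected counting measure of $V_a$ is at most $C\Lambda\lambda^{-1}\delta^{-n}\beta$, and it lies over $B(x_a,C\delta)$. For each $|t|\le(T+T_0)/2$ we apply \eqref{eq:gibbs} with the origin of time moved to $t/2$, and we then use \eqref{eq:sphere}. For $F\geq0$ on $M$, with $F^+$ its supremum over $\eta$-balls, this gives
\begin{equation}\label{eq:expect}
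\begin{gathered}
\mathbb E\,\lambda\sum_{V_a}\int_{|t|\le\iota}F(\gamma_\theta)\lesssim\Lambda\int_M\frac{F^+}{(\delta+d(\cdot,x_a))^{n-1}},\\
\mathbb E\,\lambda\sum_{V_a}\int_{\iota\le|t|\le L_\theta/2}F(\gamma_\theta)\lesssim\Lambda T\int_MF^+.
\end{gathered}
\end{equation}
So (iii) holds in expectation. A sum $X$ of independent variables in $[0,b]$ satisfies $\mathbb P(X\geq2\mathbb EX+b/\delta)\le e^{-1/\delta}$. Here $b\lesssim\lambda Tr^{3-n}=O(\eps^c)$ for the first two sums in (iii), and $b\lesssim\lambda Tr^{2-n}=\tO(1)$ for the third. A union bound over $a$ and over an $r$-net of points $x$ gives (iii) with probability tending to $1$.

\smallskip\noindent\emph{Step 3: separation.} A geodesic which comes $20r$-close to a given one spends a time $\geq r$ in its $21r$-neighborhood. By independence and \eqref{eq:expect}, the probability that this happens to a given sample is $\lesssim N\Lambda\delta^{1-n}Tr^{n-2}/\lambda\lesssim\delta^n$.

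Next, let $E$ be the set of $\theta$ with $d(\gamma_\theta(-T/4),\gamma_\theta(t-T/4))<22r$ for some $t\in[\iota,(T+T_0)/2]$. By \eqref{eq:gibbs} and \eqref{eq:sphere}, $\beta(E)\lesssim Tr^{n-1}$. A closed orbit with two points at distance $\le20r$ and at time distance $\geq\iota$ modulo $L$ spends a time $\geq r$ in $E$. These orbits thus have $\beta$-measure $\lesssim T^2r^{n-2}$, and a given sample is one of them with probability $\tO(r^{n-2})$.

The expected number of samples of either kind is therefore $\lesssim\delta^nN\Lambda/\lambda=o(\delta\Lambda/\lambda)$. Deleting them gives (i).
\end{proof}

\subsection{The finite-dimensional reduction}

For each $a$ we take a large peak with $\delta_a=t_a\delta$ and $\xi_a=\exp_{x_a}(\delta\zeta_a)$. Along each geodesic $\gamma$ of Proposition \ref{prop:geod}, of length $L$, we use Fermi coordinates $(s,y)$ in parallel frames. We place $k_\gamma:=\lfloor L/\ell\rfloor$ beads along $\gamma$, indexed cyclically, with
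$$\xi_i=(s_i,y_i),\quad s_{i+1}-s_i=\frac L{k_\gamma}(1+e_i),\quad\sum e_i=0,\quad\delta_i^m=\eps^m(1+z_i).$$
We put $y_i':=(y_{i+1}-y_i)/\ell$. The configuration is \emph{admissible} if
$$|t_a-1|,|\zeta_a|<\kappa_0:=|\ln\delta|^{-1},\qquad|z_i|,|e_i|<\kappa,\qquad|y_i|<2r,\qquad|y_i'|<2\kappa.$$
The index $a$ always denotes a large peak, while $i,k$ may denote any peak. Let $\rho_i:=\ell$ for a bead and $\rho_a:=\delta^{\frac{n-4}{n-2}}$. Let $A_i:=\delta_i^{2-m}$, so that $A_i\asymp\delta_i^m\rho_i^{2-n}\to\infty$ and $A_i^{p-1}\asymp\delta_i^2\rho_i^{-4}$. Let $D$ be the distance to the nearest center of a bead, and $\cT:=\{D<r\}$. We set $\cU_i:=B(\xi_i,\rho_i/4)$ for a bead, $\cU_a:=B(\xi_a,\rho_a/4)\setminus\cT$, and
\begin{gather*}
S:=G(v^p)+\sum_iW_i,\qquad w:=1+\sum_iw_i,\qquad w_i:=\delta_i^m(\rho_i+d_i)^{2-n},\\
\Theta_i:=\frac{A_i\delta_i^2}{(\delta_i+d_i)^4}\Big(1+\frac{d_i}{\rho_i}\Big)^{4-(n-3)p},\qquad\Omega:=1+\delta^{-n}\one_\cT+\max_i\Theta_i.
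\end{gather*}
Our norm is $\|\phi\|:=\sup|\phi|/w$. Since $(n-3)p=n+1-\frac4{n-2}>n$, we have for all $R\geq0$
\begin{equation}\label{eq:Theta}
\int\Theta_i\lesssim\frac{\delta_i^2}{\rho_i^2}\,\delta_i^m,\qquad G(\Theta_i\one_{d_i\geq R\delta_i})\lesssim\Big(\frac1{(1+R+d_i/\delta_i)^2}+\frac{\delta_i^2}{\rho_i^2}\Big)w_i.
\end{equation}

\begin{lemma}\label{lem:weights}
{\rm(a)} We have $w\lesssim S$ and $S^{p-1}w\lesssim\Omega$. On $\cU_i$, $w\asymp A_i$, $S=B_i+O(A_i)$ and $\Omega\asymp\Theta_i$. If $\|\phi\|\lesssim1$, then $(S+\phi)_+^p=\sum B_i^p+O(\Omega)$.

{\rm(b)} $S\to v$ in $L^1$, $\int(\Omega-1)\to0$, $\int_\cT(S+\Omega)=O(\eps^c)$ and $G\Omega\lesssim w$.

{\rm(c)} Assume that $|f|\lesssim\Omega$, that $f\to0$ in measure, and that $f=o(\Omega)$ on $\bigcup_i(\cU_i\cap B(\xi_i,R\delta_i))$ for every fixed $R$. Then $\|G|f|\|\to0$.
\end{lemma}

\begin{proof}
(a) The separation of the $x_a$ gives $\sum w_a\lesssim1+\max w_a$. The beads within distance $r$ of a given point lie along one arc, by (i), and contribute $O(\lambda(\ell+D)^{3-n})$ to $w$. By (iii), the other beads contribute $\lesssim N\Lambda T+\sum\Lambda(\delta+d_a)^{3-n}\lesssim1+\sum w_a$. Hence
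$$w\lesssim1+\max_aw_a+\hat w,\qquad\hat w:=\lambda(\ell+D)^{3-n},$$
and $\hat w\le1$ outside $\cT$. This gives $w^p\lesssim\Omega$ and, with \eqref{eq:W}, the claims on $\cU_i$. Moreover $S\asymp w+\sum W_i\one_{d_i<\rho_i/4}$, and at each point this sum contains at most one bead and one large peak. For the bead, $W_i^{p-1}w\lesssim\Theta_i$. For the large peak, $W_a^{p-1}w\lesssim\Theta_a+(W_a^p+\hat w^p)\one_\cT\lesssim\Omega$. So $S^{p-1}w\lesssim\Omega$. Finally, either $S=O(w)$, or $S=B_i+O(w)$ where $i$ is the smaller of these peaks. The remaining $B_k^p$ add up to $O(w^p)$, and the last claim follows.

(b) The beads satisfy $\sum\delta_i^m\lesssim N\Lambda T\to0$. Hence $\sum B_i^p\rightharpoonup Pv-v^p$ as measures, so $S\to v$ in $L^q$ for $q<\frac n{n-2}$. Also $|\cT|\lesssim r^{n-1}/\lambda\le r$ and $G\one_\cT\lesssim|\cT|^{2/n}$. The rest follows from \eqref{eq:Theta}.

(c) We have $|f|\lesssim o(\Omega)+\min(|f|,1)+\delta^{-n}\one_\cT+\sum\Theta_i\one_{d_i\geq R\delta_i}$. We apply $G$, use \eqref{eq:Theta}, and let $\eps\to0$ and then $R\to\infty$.
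\end{proof}

\noindent Let $Z_0:=mU+x\cdot\nabla U$ and $Z_l:=\partial_lU$, $1\le l\le n$. They span the finite energy solutions of $\Delta\Phi=pU^{p-1}\Phi$ (Bianchi--Egnell \cite{BE}). Let $\psi\geq0$ be a nonzero smooth radial function supported in the unit ball. In normal coordinates at $\xi_i$ we set $Y_{il}(x):=A_i\delta_i^{-2}(\psi Z_l)(x/\delta_i)$, so that $|Y_{il}|\lesssim\Theta_i$. We write $q_i:=\sum_lc_{il}Y_{il}$.

\begin{lemma}\label{lem:linear}
For $\eps$ small, $f\in L^\infty(M)$ and $b_{il}\in\rr$, the problem
$$P\phi-pS^{p-1}\phi=f+\sum q_i,\qquad\int\phi Y_{il}=\delta_i^4b_{il}$$
has a unique solution $(\phi,(c_{il}))$, and $\|\phi\|+\max|c_{il}|\lesssim\|G|f|\|+\max|b_{il}|$. If the right-hand side is bounded and $f\to0$ in $L^1$, then $\phi\to0$ in $L^1$.
\end{lemma}

\begin{proof}
Suppose first that $\|\phi\|+\max|c_{il}|$ is bounded and $f\to0$ in $L^1$. Then $P\phi$ is bounded in $L^1$, so $\phi$ subconverges in $L^1$. By Lemma \ref{lem:weights}, $S^{p-1}\phi$ is uniformly integrable and $\sum q_i\to0$ in $L^1$. The limit lies in the kernel of $P-pv^{p-1}$, so it is $0$.

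By the Fredholm alternative, it remains to prove the estimate. If it fails, then along a sequence $\eps\to0$ we have $\|\phi\|+\max|c_{il}|=1$ and $\|G|f|\|+\max|b_{il}|\to0$. In particular $f\to0$ in $L^1$, so $\phi\to0$ in $L^1$.

Take any sequence of beads $i$, and rescale $(\phi-Gf)/A_i$ by $\delta_i$ around $\xi_i$. As $P(\phi-Gf)=O(\Omega)$, \eqref{eq:Theta} shows that a subsequence converges in $C^1_{loc}(\rn)$ to some $\Phi$ with $|\Phi|\lesssim(1+|x|)^{-2}$ and
$$\Delta\Phi-pU^{p-1}\Phi=\psi\sum c_lZ_l,\qquad\int\psi Z_l\Phi=0.$$
Testing with the $Z_l$ gives $c_l=0$. Then $\Phi$ has finite energy, by iterating its decay, and so $\Phi=0$. Thus, uniformly over the beads, $c_{il}\to0$ and $\phi=o(A_i)$ on $B(\xi_i,R\delta_i)$ for fixed $R$.

Lemma \ref{lem:weights}(c) now gives $\|\phi-\phi'\|\to0$, where $\phi':=G(p\one_{M\setminus\cT}S^{p-1}\phi+\sum q_a)$, and $|P\phi'|\lesssim1+\sum\Theta_a$. We repeat the rescaling with $\phi'$ at the large peaks. By Lemma \ref{lem:weights}(b), the set $\cT$ disappears in the limit, both from the equation and from the integral conditions. So $c_{al}\to0$ and $\phi=o(A_a)$ on $\cU_a\cap B(\xi_a,R\delta_a)$. Lemma \ref{lem:weights}(c) applied to $pS^{p-1}\phi+\sum q_i$ then gives $\|\phi\|\to0$, a contradiction.
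\end{proof}

\begin{proposition}\label{prop:red}
For $\eps$ small, there is a $C^1$ map assigning to each admissible configuration a function $u$ such that
$$Pu=u_+^p+\sum q_i,\qquad\int(u-B_i)Y_{il}=0,\qquad\|u-S\|+\max|c_{il}|\lesssim1,$$
and $u\to v$ in $L^1$. At a critical point of $\cJ:=J(u)$ we have $u\in\cS$.
\end{proposition}

\begin{proof}
Let $\phi_0$ be given by Lemma \ref{lem:linear} with $f=S^p-PS$ and $\delta_i^4b_{il}=\int(B_i-S)Y_{il}$. By Lemma \ref{lem:weights}, $b_{il}=O(1)$, $|f|\lesssim\Omega$ and $f\to0$ in measure, hence in $L^1$. So $\|\phi_0\|\lesssim1$ and $\phi_0\to0$ in $L^1$. Lemma \ref{lem:weights}(c) gives $\|G(|\phi_0|^{p-1}w)\|\to0$, because $w^p=o(\Theta_i)$ on $\cU_i\cap B(\xi_i,R\delta_i)$.

Let $\mathcal N(\phi):=(S+\phi)_+^p-S^p-pS^{p-1}\phi$. Since $p<2$,
$$|\mathcal N(\phi)-\mathcal N(\phi')|\lesssim(|\phi|+|\phi'|)^{p-1}|\phi-\phi'|.$$
Thus $\|G|\mathcal N(\phi_0)|\|\to0$, and solving the linear problem with source $f+\mathcal N(\phi)$ is a contraction of a small fixed ball around $\phi_0$. Its fixed point satisfies $\|\phi-\phi_0\|\to0$. We set $u:=S+\phi$, which is $C^1$ in the configuration by the implicit function theorem.

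Differentiating the integral conditions in the parameters of the peak $i$ gives $\int Y_{kl}\,\partial u=0$ for $k\neq i$. Hence
\begin{equation}\label{eq:dJ}
\begin{split}
\partial\cJ=\int q_i\,\partial u&=\int q_i\,\partial B_i-\sum_lc_{il}\int(u-B_i)\,\partial Y_{il}\\
&=\int q_i\,\partial B_i+O\big(\delta_i^4\max_l|c_{il}|\big).
\end{split}
\end{equation}
The matrix $\delta_i^{-2}\int Y_{il}\,\partial B_i$ has an invertible limit. So at a critical point all $c_{il}$ vanish. Then $u=G(u_+^p)\not\equiv0$ is positive and smooth.
\end{proof}

\subsection{The gradient of the reduced functional}

For beads of the same chain with $0<|k-i|\le r/\ell$ we put
$$d_{ik}:=d(\xi_i,\xi_k),\qquad I_{ik}:=\omega b_0^2(\delta_i\delta_k)^md_{ik}^{2-n}=\frac{a_0\eps^2}{n-2}\,\pi_{|k-i|}\,(1+O(\kappa)).$$
Sums involving $I_{ik}$ run over such pairs only.

\begin{lemma}\label{lem:direct}
For a large peak $a$ and a bead $i$,
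$$\nabla_{(t_a,\zeta_a)}\cJ=\delta^2\big(\nabla\mathcal E(t_a,\zeta_a)+O(\delta^c)\big),\qquad\delta_i\partial_{\delta_i}\cJ=a_0\delta_i^2-m\sum_kI_{ik}+O(\eps^{2+c}).$$
\end{lemma}

\begin{proof}
Let $i$ be any peak. We claim that
\begin{equation}\label{eq:errors}
A_i\int\Theta_i+A_i^p\int_{d_i<\rho_i/4}S+\int_{M\setminus\cU_i}(\Omega W_i+SB_i^p)=O(\delta_i^{2+c}).
\end{equation}
If $i$ is large, $\cT$ contributes $O(\eps^c)$ by Lemma \ref{lem:weights}(b), and we ignore it. The first two terms are then $\lesssim\delta_i^2(\delta_i/\rho_i)^2$. The term $SB_i^p$ is controlled by the second one, because $PS\geq0$ and $G(B_i^p\one_{d_i\geq\rho_i/4})\lesssim G(A_i^p\one_{d_i<\rho_i/4})$. For the term $\Omega W_i$, note that $\int W_i\lesssim\delta_i^m\le\delta_i^{5/2}$. By \eqref{eq:Theta}, the $\Theta_k$ of peaks of the same kind as $i$ contribute $\lesssim(\delta_i/\rho_i)^2\delta_i^mA_i$. The rest of $\Omega-1$ is $\tO(1)$ if $i$ is a bead, and has integral $O(\eps^c)$ if $i$ is large. This proves \eqref{eq:errors}.

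The function $Pu-\sum_kB_k^p-q_i$ is equal to $pB_i^{p-1}(u-B_i)+O(A_i^p)$ on $\cU_i$, and it is $O(\Omega)$ elsewhere. We insert this in the identity
$$\int(Pu-B_i^p)\,\partial W_i=\int(u-W_i)\,\partial(B_i^p).$$
On $\cU_i$ we have $\partial W_i=\partial B_i+O(A_i)$, and the terms $pB_i^{p-1}(u-B_i)\partial B_i$ cancel. With \eqref{eq:dJ} and \eqref{eq:errors} we get
$$\partial\cJ=\int(B_i-W_i)\,\partial(B_i^p)-\sum_{k\neq i}\int B_k^p\,\partial W_i+O(\delta_i^{2+c}).$$
The first term is given by \eqref{eq:single}.

If $i$ is a bead and $\partial=\delta_i\partial_{\delta_i}$, a bead of the same chain with $|k-i|\le r/\ell$ contributes $mI_{ik}(1+O(\eps^c))$ to the sum. By (iii), all the other peaks contribute $\tO(\eps^m)$.

If $i=a$, the other large peaks contribute $O(\delta^m)$. As $\|\partial W_a\|_{C^1}=\tO(1)$, the beads contribute $b_0\lambda\sum_\gamma\int_\gamma\partial W_a+\tO(\kappa)$. By (iii), up to $O(\delta^m)$, only the arcs $|t|\le\iota$ with $\theta\in V_a$ matter. The function $F(\theta):=\int_{-\iota}^\iota\partial W_a(\gamma_\theta)\,dt$ satisfies $|F|\lesssim\delta^{1-m}$ and $\operatorname{Lip}F\lesssim\delta^{-m}$. By (ii), these arcs contribute $b_0\Lambda\int F\,d\varrho_a+O(\delta^3)$. Rescaling by $\delta$ at $x_a$ gives the result.
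\end{proof}

\noindent The forces on the centers of the beads must be known much more precisely, and we obtain them from a Pohozaev identity. Fix $\gamma$. The $j$-th \emph{gap} is the part $s_j+\ell/3<s<s_j+2\ell/3$ of the tube $|y|\le4r$. For a vector field $X$, we let $\dot d(x,x'):=(X_x+X_{x'})\,d(x,x')$. This is the integral of $\frac12\mathcal L_Xg(\mathbf t,\mathbf t)$ over the geodesic segment $[x,x']$ with unit tangent $\mathbf t$.

\begin{lemma}\label{lem:force}
Let $b\in\{r,1\}$, and let $X$ be a smooth field on the tube with $|X|\lesssim1$. Assume that $|\nabla X|\lesssim b/\ell$ in at most two exceptional gaps, and that $|\nabla X|+|\nabla^2X|\lesssim1$ and $|\mathcal L_Xg|\lesssim r$ elsewhere. Then, summing over the beads of $\gamma$,
$$\sum_i\partial_{\xi_i}\cJ\cdot X(\xi_i)=(n-2)\sum_{i<k}\frac{I_{ik}}{d_{ik}}\,\dot d(\xi_i,\xi_k)+O(\eps^cb\tau).$$
\end{lemma}

\begin{proof}
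By \eqref{eq:scales}, we may discard a total error $\tO(\lambda)$, as well as an error $O(\ell\eps^2)$ for each of the $\tO(1/\ell)$ beads.

\smallskip\noindent\emph{Step 1.} In normal coordinates at $\xi_i$, let $X_i(x):=X(\xi_i)+\mathsf A_ix$, where $\mathsf A_i$ is the skew part of $\nabla X(\xi_i)$. Then $|\mathcal L_{X_i}g|\lesssim d_i$. On $\cU_i$ we have $|X-X_i|\lesssim r\ell$ and $|\nabla(X-X_i)|\lesssim r$. Using cutoffs in $\cU_i$, we may thus assume that $X=X_i$ on $B(\xi_i,\ell/8)$, while keeping the values $X(\xi_i)$ and the bounds on $X$ and $\mathcal L_Xg$.

Let $\cX u:=Xu+\frac1{p+1}u\dv X$, so that $u_+^p\,\cX u=\frac1{p+1}\dv(u_+^{p+1}X)$. We have $X_iB_i=-X(\xi_i)\cdot\partial_{\xi_i}B_i$. Moreover $\int q_iu\dv X$ and, after integration by parts, $\int q_iX(u-B_i)$ are $O(\eps^3)$. So \eqref{eq:dJ} gives
$$\partial_{\xi_i}\cJ\cdot X(\xi_i)=-\int q_i\,\cX u+O(\eps^3).$$

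\smallskip\noindent\emph{Step 2.} Let $\chi$ be a cutoff equal to $1$ for $|y|\le3r$ and to $0$ for $|y|\geq4r$. Let $f:=\chi u_+^p+\sum q_i$, with the sum over the beads of $\gamma$. Outside $\cT$ we have $u=\tO(1)$. Hence $\int\chi u_+^p\cX u=\tO(r^{n-2})=\tO(\lambda)$, and it remains to compute $-\int f\,\cX u$.

We cut the tube at the midpoints $(s_i+s_{i+1})/2$ into slabs $\Sigma_i\ni\xi_i$. On $\Sigma_i$, every other bead satisfies $d_k\gtrsim\ell+d_i$. By Lemma \ref{lem:weights} and \eqref{eq:Theta}, $f\one_{\Sigma_i}=f_i'+f_i''$, where $f_i':=B_i^p\one_{d_i<\ell/16}$ and
\begin{equation}\label{eq:slab}
|f_i''|\lesssim(\Theta_i+\delta^{-n})\one_{\Sigma_i},\qquad\int|f_i''|\lesssim\eps^{m+c},\qquad G|f_i''|\lesssim\eps^{2-m}.
\end{equation}
In particular $\int|f|(1+|\dv X|)=\tO(\lambda)$. The function $Pu-f$ is $\tO(1)$ outside the tubes of the other geodesics, and has mass $O(\eps^m)$ in each of their slabs. By (i) and (iii), $u-Gf$ and its gradient are $\tO(1)$ in the tube of $\gamma$. Therefore
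$$\int f\,\cX u=\frac12\iint f(x)f(x')K(x,x')+\tO(\lambda),\qquad K:=(\cX_x+\cX_{x'})G.$$
Again by (i) and (iii), the pairs of slabs with $|k-i|>r/\ell$ contribute $\tO(\lambda)$.

\smallskip\noindent\emph{Step 3.} Let $0\le k-i\le r/\ell$. On $\Sigma_i\times\Sigma_k$,
\begin{equation}\label{eq:K}
K=-(n-2)\,\omega\,d^{1-n}\dot d+O\big(d^{2-n}(|\dv X(x)|+|\dv X(x')|+d)\big).
\end{equation}
The segment $[x,x']$ stays in the tube by convexity, and it is within $O(r^3)=o(\ell)$ of the coordinate segment. Let $M_{ik}:=b/\ell$ if an exceptional gap meets $\Sigma_{i-1}\cup\dots\cup\Sigma_{k+1}$, and $M_{ik}:=r$ otherwise. Then $|\dot d|\lesssim M_{ik}d$ and $|K|\lesssim M_{ik}d^{2-n}$. Moreover
$$\sum_{i\le k}E_{ik}=\tO(b\tau),\qquad\hbox{where }E_{ik}:=\eps^2(1+k-i)^{2-n}M_{ik},$$
so errors $O(\eps^cE_{ik})$ may also be discarded. There are four kinds of terms.

(1) The term $f_i'\otimes f_i'$. We extend $X_i$ to $M$ with a fixed cutoff, and use it in place of $X$. Its kernel is $O(d^{2-n}(d_i(x)+d_i(x')))$, so replacing $f_i'$ by $B_i^p$ costs $O(\ell\eps^2)$. Since $\int B_i^p\cX B_i=0$, an integration by parts, \eqref{eq:W} and \eqref{eq:single} give
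$$\int B_i^p\,\cX W_i=\int(W_i-B_i)\,X(\xi_i)\cdot\partial_{\xi_i}(B_i^p)+O(\eps^3)=O(\eps^3).$$

(2) The term $f_i'\otimes f_i''\one_{d_i<\ell/8}$. Here $|K|\lesssim\ell d^{2-n}$, and \eqref{eq:slab} gives $O(\ell\eps^2)$.

(3) The other terms containing some $f''$. Either both factors are of type $f''$, or their supports are at distance $\gtrsim\ell$. If $k-i\geq2$, this distance is $\gtrsim(k-i)\ell$. In all cases \eqref{eq:slab} gives $O(\eps^cE_{ik})$.

(4) The terms $f_i'\otimes f_k'$ with $i<k$. On their support, a product of two balls of radius $\ell/16$, and in normal coordinates at $\xi_i$, the function $d\,\dot d$ is a polynomial of degree $\le2$ up to $O(d_{ik}^3)$. This polynomial is $O(M_{ik}d_{ik}^2)$, so its gradient is $O(M_{ik}d_{ik}^2/\ell)$. We also have $|\dv X|\lesssim\ell$ there, $\int f_i'=b_0\delta_i^m(1+O(\eps^c))$ and $\int d_if_i'\lesssim\eps^{m+1}$. Hence \eqref{eq:K} gives
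$$\iint f_i'f_k'K=-(n-2)\frac{I_{ik}}{d_{ik}}\,\dot d(\xi_i,\xi_k)+O(\eps^cE_{ik}+I_{ik}d_{ik}).$$
Since $\sum_kI_{ik}d_{ik}\lesssim\ell\eps^2$, the lemma follows.
\end{proof}

\noindent In Fermi coordinates, the force transmitted through the $j$-th gap is
$$N_j=(N_j^s,N_j^\perp):=(n-2)\sum_{i\le j<k}\frac{I_{ik}}{d_{ik}^2}\,(\xi_k-\xi_i).$$
The coordinate fields have covariant derivatives $O(r)$. We multiply one of them by a function of $s$ that rises from $0$ to $1$ in the gap $j$ and returns to $0$ in the gap $j'$. Lemma \ref{lem:force} with $b=1$ gives
\begin{equation}\label{eq:flux}
\sum_{j<i\le j'}\partial_{\xi_i}\cJ=N_j-N_{j'}+O(\eps^c\tau)
\end{equation}
for $0<j'-j\le1/\ell$, and then for $0<j'-j\le k_\gamma$ by summation.

\subsection{Existence of a critical point}

\noindent\emph{Step 1: the straight chain.} Fix $\gamma$, and let $\bar e_{ik}$ be the mean of $e_i,\dots,e_{i+k-1}$. We define
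$$\mathcal I(z,e):=\frac12\sum_i(1+z_i)^{2/m}-\frac1{n-2}\sum_i\sum_{k\geq1}\pi_k\frac{(1+z_i)(1+z_{i+k})}{(1+\bar e_{ik})^{n-2}}.$$
We have $d_{ik}=|s_k-s_i|(1+O(\kappa^2))$. At fixed $s_0$, the derivative $\partial_{e_j}-\partial_{e_{j'}}$ translates the beads $j<i\le j'$. So Lemma \ref{lem:direct} and \eqref{eq:flux} show that
\begin{equation}\label{eq:model}
\partial_{z_j}(\cJ-a_0\eps^2\mathcal I)\ \hbox{ and }\ (\partial_{e_j}-\partial_{e_{j'}})(\cJ-a_0\eps^2\mathcal I)\ \hbox{ are }O(\eps^2\kappa^2).
\end{equation}
The origin is a critical point of $\mathcal I$ on $\{\sum e_i=0\}$. Let $Q$ be the quadratic part of $\mathcal I$ there. We claim that, uniformly in $k_\gamma$, if $\sum e_i=0$ then
\begin{equation}\label{eq:Q}
|z|_\infty+|e|_\infty\lesssim\sigma:=\max_j|\partial_{z_j}Q|+\max_{j,j'}|\partial_{e_j}Q-\partial_{e_{j'}}Q|.
\end{equation}
With $\vartheta_{ik}:=z_i+z_{i+k}-(n-1)\bar e_{ik}$, we compute
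$$\partial_{e_j}Q=\sum_k\pi_k\avg_{j-k<i\le j}\vartheta_{ik},\qquad m\,\partial_{z_j}Q=\frac{4z_j}{n-2}-\sum_k\pi_k\avg_{i\in\{j-k,j\}}(\vartheta_{ik}+\bar e_{ik}).$$
Their means over $j$ are $2\bar z$ and $(\frac4{n-2}-2)\bar z$, where $\bar z$ is the mean of $z$. Hence $|\partial_{e_j}Q|\lesssim\sigma$. Let $\vartheta:=\max_i|\vartheta_{i1}|$ and
$$\varsigma:=1-\pi_1\le\sum_{k\geq2}k^{2-n}\le0.037\cdot2^{7-n}\le\frac{0.185}{n-2}.$$
We have $(n-1)|e|_\infty\le2|z|_\infty+\vartheta$, and thus $|\vartheta_{ik}|\le4|z|_\infty+\vartheta$. The first formula gives $(1-2\varsigma)\vartheta\le4\varsigma|z|_\infty+C\sigma$. Therefore
$$\vartheta\le\frac{0.8}{n-2}|z|_\infty+C\sigma,\qquad|e|_\infty\le\frac2{n-2}|z|_\infty+C\sigma.$$
The second formula then gives
$$\frac4{n-2}|z|_\infty\le\vartheta+4\varsigma|z|_\infty+|e|_\infty+C\sigma\le\frac{3.54}{n-2}|z|_\infty+C\sigma,$$
which proves \eqref{eq:Q}. In particular $Q$ is nondegenerate on $\{\sum e_i=0\}$.

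\medskip\noindent\emph{Step 2: a constrained critical point.} Let $Z$ collect all the variables $(t_a-1,\zeta_a)$, $z_i$ and $e_i$, with $\sum e_i=0$ on each chain. Let $\mathcal Q(Z)$ be the sum of the forms $a_0\eps^2Q$ over the chains and of $\frac{\delta^2}2\nabla^2\mathcal E(1,0)$ over the large peaks. It is nondegenerate. The phases $s_0$ of the chains range over a torus. The $y_i$, transported to $\gamma(s_0)$, form a vector $y$ in a flat Euclidean bundle over this torus. In each fiber we consider the compact convex set
$$\mathcal C:=\{|y_i|\le r\hbox{ and }|y_i'|\le\kappa\hbox{ for all }i\},$$
which is constant in parallel frames.

We define a map $\Pi$ as follows. It applies to each coordinate of $Z$ a smooth truncation with derivative in $[0,1]$, and it then subtracts from the $e_i$ their mean on each chain. We choose the truncations so that $\Pi$ takes its values in a compact part of the admissible range, and so that they are the identity on $[-c\kappa,c\kappa]$ for the beads and on $[-c\kappa_0,c\kappa_0]$ for the large peaks. Let $\chi_1(y)$ be a cutoff equal to $1$ near $\mathcal C$ and supported in the admissible range. For fixed $\eps$ and $l\geq1$, consider
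$$\mathcal Q(Z)+\chi_1(y)\,(\cJ-\mathcal Q)(\Pi Z,s_0,y)+l\operatorname{dist}(y,\mathcal C)^2.$$
The middle term is bounded in $C^1$. So this function satisfies the Palais--Smale condition, is bounded below when the negative component of $Z$ for $\mathcal Q$ vanishes, and tends to $-\infty$ along that component. The saddle point theorem \cite{Rab} gives a critical point. As $l\to\infty$, these points stay bounded and approach $\mathcal C$. At a limit point, $\mathcal Q+(\cJ-\mathcal Q)\circ\Pi$ is critical in $(Z,s_0)$, and $-\nabla_y\cJ$ lies in the normal cone of $\mathcal C$ at $y$.

By \eqref{eq:model} and \eqref{eq:Q}, this point satisfies $|z|_\infty+|e|_\infty\lesssim\kappa^2$. By Lemmas \ref{lem:E} and \ref{lem:direct}, $|t_a-1|+|\zeta_a|\lesssim\kappa_0^2+\delta^c$. Hence $\Pi$ is the identity near it. So all derivatives of $\cJ$ in $t_a,\zeta_a,\delta_i,s_i$ vanish, and on each chain
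\begin{equation}\label{eq:KKT}
\tau^{-1}\partial_{y_i}\cJ+\alpha_iy_i+\nu_{i-1}y_{i-1}'-\nu_iy_i'=0.
\end{equation}
Here $\alpha_i,\nu_i\geq0$, with $\alpha_i=0$ unless $|y_i|=r$, and $\nu_i=0$ unless $|y_i'|=\kappa$. It remains to show that these multipliers vanish.

\medskip\noindent\emph{Step 3: the $\nu_i$ vanish.} Let $F_j:=\tau^{-1}N_j^\perp+\nu_jy_j'$. Up to $O(\kappa^2)$, $\tau^{-1}N_j^\perp$ is an average of the $y_i'$ in which $y_j'$ has weight at least $1-\varsigma$. With \eqref{eq:flux} and \eqref{eq:KKT}, this gives
$$|F_j-(1+\nu_j)y_j'|\le\frac\kappa{12},\qquad F_{j'}=F_j+\sum_{j<i\le j'}\alpha_iy_i+O(\eps^c).$$
Suppose that some $\nu_j>0$. Then $F^*:=\max|F_j|\geq\frac{11}{12}\kappa$. We relabel the beads so that $|F_0|=F^*$. Since $F_0\cdot y_0'>0$, either $F_0\cdot y_1\geq0$ or $F_0\cdot y_0\le0$. Reversing the orientation if necessary, we assume the former.

Let $\tilde F_j:=F_0+\sum_{0<i\le j}\alpha_iy_i$ for $0\le j\le1/\ell$. Then $|\tilde F_j|\le2F^*$ and $|\tilde F_j-(1+\nu_j)y_j'|\le\kappa/10$. Whenever $|\tilde F_j|\geq F^*$, it follows that $|y_j'|\geq0.8\kappa$ and $\tilde F_j\cdot y_j'\geq\kappa F^*/2$. We have
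$$|\tilde F_j|^2\geq|\tilde F_{j-1}|^2+2\alpha_j\tilde F_{j-1}\cdot y_j,\qquad\tilde F_j\cdot y_{j+1}\geq\tilde F_{j-1}\cdot y_j+\ell\,\tilde F_j\cdot y_j'.$$
By induction, $|\tilde F_j|\geq F^*$ and $\tilde F_j\cdot y_{j+1}\geq j\ell\kappa F^*/2$. For $j=\lfloor1/\ell\rfloor$ we get $\kappa\lesssim r$, which is false.

\medskip\noindent\emph{Step 4: the $\alpha_i$ vanish.} The Jacobi operator of $\gamma$ on normal fields is $Y\mapsto-Y''+\mathcal KY$, with $\mathcal K\geq c>0$ by negative curvature. Its Green's function $\mathcal G$ on the closed geodesic is a positive kernel in the sense of quadratic forms. The energy estimate and the equation show that $\mathcal G$ and $\partial_s\mathcal G$ are bounded independently of the length.

Fix $j$ and a unit normal vector $\mathbf e$ at $\gamma(s_j)$. We continue the left branch of $\mathcal G(\cdot,s_j)\mathbf e$ past $s_j$ as a Jacobi field, and join it to the right branch with a cutoff in the $j$-th gap. The resulting smooth field $Y$ satisfies $Y(s_i)=\mathcal G(s_i,s_j)\mathbf e$ for all $i$, and $|Y|+|Y'|\lesssim1$. It is a Jacobi field outside this gap. In the gap, $|Y''|\lesssim1/\ell$ and $\int(\mathcal KY-Y'')\,ds=\mathbf e+O(\ell)$. Let
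$$X:=Y(s)\cdot\partial_y-(Y'(s)\cdot y)\,\partial_s.$$
In Fermi coordinates $g$ is Euclidean up to $O(|y|^2)$, and $g_{ss}=1+\mathcal Ky\cdot y+O(|y|^3)$. Hence $|\mathcal L_Xg|\lesssim r(1+|Y''|)$ and
$$\tfrac12\mathcal L_Xg(\partial_s,\partial_s)=(\mathcal KY-Y'')\cdot y+O(r^2+r^3|Y''|).$$
So Lemma \ref{lem:force} applies with $b=r$. The segments $[\xi_i,\xi_k]$ have direction $\partial_s+O(\kappa)$, and $y=y_j+O(\kappa r)$ on those which cross the gap. Thus
$$\dot d(\xi_i,\xi_k)=\one_{i\le j<k}\big(\mathbf e\cdot y_j+O(\kappa r)\big)+O(\kappa r\,d_{ik}).$$
Moreover $(n-2)\sum_{i\le j<k}I_{ik}/d_{ik}=\tau(1+O(\kappa))$. Since $\partial_{s_i}\cJ=0$ and $\nu_i=0$, Lemma \ref{lem:force} and \eqref{eq:KKT} give
$$-\sum_i\alpha_i\,y_i\cdot\mathcal G(s_i,s_j)\mathbf e=\mathbf e\cdot y_j+\tO(\kappa r).$$
For each $j$ with $\alpha_j>0$ we take $\mathbf e=y_j/r$, multiply by $r\alpha_j$, and sum over $j$:
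$$0\geq-\sum_{i,j}\alpha_i\alpha_j\,y_i\cdot\mathcal G(s_i,s_j)y_j=(1+o(1))\,r^2\sum_j\alpha_j.$$
So all $\alpha_j$ vanish, and we have found a critical point of $\cJ$. Proposition \ref{prop:red} gives $u_\eps\in\cS$ with $u_\eps\to v$ in $L^1$. With Lemma \ref{lem:dense}, this proves Theorem \ref{th:main} for $n\geq7$.

\subsection{Low dimensions and the corollary}\label{sec:low}

For $x_0\in M$, the function $G(d(x_0,\cdot)^{-2})$ has a logarithmic singularity at $x_0$, so its small positive multiples belong to $\cS^+$. By Lemma \ref{lem:dense}, there are smooth strict supersolutions $v$ with arbitrarily large maximum. Suppose that $u_k\in\cS$ converges to such a $v$ in $L^1$. Since $u_k\geq e^{-tP}u_k\to e^{-tP}v$ uniformly for each $t>0$, we have $u_k\geq\frac12\max v$ on some ball for large $k$. On the other hand, $(u_k)$ is unbounded in every ball, since $v$ solves \eqref{eq:1} in none. The next proposition therefore completes the proof of Theorem \ref{th:main}. Its proof is a variant of the range of influence argument of \cite{Dr1,Dr2}.

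\begin{proposition}
Let $3\le n\le6$. There is $C_0=C_0(M,g,h)$ such that any sequence in $\cS$ with $u_k\geq C_0$ on an open ball $\mathcal O$ is locally bounded in $\mathcal O$.
\end{proposition}

\begin{proof}
Suppose not, and pass to subsequences freely. Let $x_k$ maximize $d(\cdot,\partial\mathcal O)^nu_k$ in $\mathcal O$, and write $u_k(x_k)=U(0)\delta_k^{-m}$. Then $d(x_k,\partial\mathcal O)/\sqrt{\delta_k}\to\infty$, and $u_k\le(1+o(1))u_k(x_k)$ at distances $O(\sqrt{\delta_k})$ from $x_k$. By Caffarelli--Gidas--Spruck \cite{CGS}, $u_k$ rescaled by $\delta_k$ converges to $U$. Let $U_k(s):=\delta_k^{-m}U(s/\delta_k)$, and let $R_k$ be the largest radius such that $u_k\le2U_k(d(x_k,\cdot))$ on $B(x_k,R_k)$. Then $R_k/\delta_k\to\infty$ and $C_0\le2U_k(R_k)$, so that $R_k=O(\sqrt{\delta_k})$.

The functions $\hat u_k(x):=u_k(\exp_{x_k}(R_kx))/U_k(R_k)$ converge in $L^1_{loc}(\rn)$, and in $C^1_{loc}$ of the punctured unit ball, to $|x|^{2-n}+H$. Here $H\geq0$ is superharmonic in $\rn$ and harmonic in the unit ball. We claim that $H(0)\geq c(n)>0$. There are points $z_k\to z$ with $|z_k|=1$ and $\hat u_k(z_k)=2$. If $R_k^mu_k$ is bounded on the image of $B(z,\frac12)$, then Harnack's inequality shows that $H$ is harmonic there and that $H(z)=1$, and the claim follows. Otherwise the usual selection of a point gives a second peak in the image of $B(z,\frac34)$, with scale $o(R_k)$. This scale is at least $\delta_k/2$ by the choice of $x_k$. The peak thus carries $\int u_k^p\geq c\,\delta_k^m$. So $\Delta H$ has mass at least $c(n)$ in $B(z,1)$, and the claim follows again.

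We now write Pohozaev's identity on $B(x_k,R_k/2)$ in normal coordinates. The boundary term is $(H(0)+o(1))(\delta_k/R_k)^{n-2}$ times a nonzero dimensional constant. By the bound $u_k\le2U_k$ and elliptic estimates, the interior terms are $O(\int_{|x|<R_k}U_k^2)$, which is $O(\delta_k^m)$ because $n\le6$. Thus $C_0\delta_k^m\lesssim(\delta_k/R_k)^{n-2}\lesssim\delta_k^m$, with constants depending only on $(M,g,h)$. This is impossible for $C_0$ large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $u_k\in\cS$ converge to a smooth positive strict supersolution $v$. If a subsequence were bounded in $L^q$ of some ball with $q>p$, then $v$ would solve \eqref{eq:1} in that ball. Together with Lemma \ref{lem:dense}, this proves the first two claims. For the last one, we take $\sum_{j\geq1}2^{-j}v_j\in\cS^+$, where the $v_j\in\cS^+$ have logarithmic singularities at a dense sequence of points.
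\end{proof}

\end{document}
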